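# Taimanov's conjecture on integrable geodesic flows is false for smooth integrals and true for analytic ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taimanov conjectured that a closed $n$-manifold with a Liouville integrable geodesic flow satisfies $b_k\le\binom nk$. We disprove this for smooth first integrals. In every dimension $n\ge6$ there are analytic Riemannian manifolds with smoothly integrable geodesic flow, tame singular set and arbitrarily large $b_1,\dots,b_{n-1}$. Their fundamental groups contain nonabelian free groups. For analytic first integrals we prove the conjecture in every dimension, with no assumption on the fundamental group. The proof establishes the Paternain–Petean conjecture on manifolds of zero entropy for all virtually nilpotent fundamental groups. We also show that an integrable geodesic flow can have positive entropy only where its integrals are dependent to infinite order.

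## 1. Introduction

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge2$, with universal cover $\tilde M$ and rational Betti numbers $b_k(M)$. Let $H$ be the kinetic energy on $T^*M$, let $S^*M=H^{-1}(1/2)$, and let $h_{\rm top}(g)$ be the topological entropy of the geodesic flow on $S^*M$.

The flow is **smoothly integrable** if there are Poisson commuting $C^\infty$ functions $F_1=H,F_2,\dots,F_n$ near $S^*M$ whose differentials are independent on an open dense subset of $S^*M$ of full measure. It is **analytically integrable** if $M$, $g$ and the $F_i$ are also real-analytic. Following Butler [Bu2], it is **$n$-semisimple** if the complement of a nowhere dense, tamely embedded polyhedron in $S^*M$ is fibred by invariant $n$-tori and covered by angle-action charts.

### Previous results

The problem of deciding which manifolds carry integrable geodesic flows goes back to Kozlov [Koz], who excluded analytic integrability on surfaces of genus at least two. Kolokol'tsov [Kol] excluded integrals polynomial in the momenta for smooth metrics on these surfaces. In all dimensions, Taimanov [T] proved that analytic integrability forces $\pi_1(M)$ to be virtually abelian and $b_1(M)\le n$. In the early 1990s he proposed the following inequalities, which are stated as Conjecture 1 in Bolsinov–Taimanov [BT2, §7].

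> **Conjecture.** If the geodesic flow of $M$ is smoothly integrable, then
> $$b_k(M)\le b_k(T^n)=\binom nk\quad\text{for all }k.\tag{1}$$

*Smooth integrals.* Butler [Bu1] and Bolsinov–Taimanov [BT1] found smoothly integrable flows on nilmanifolds and solvmanifolds whose fundamental groups are not virtually abelian. These manifolds satisfy (1). Butler [Bu2] proved that a 3-manifold with a 3-semisimple geodesic flow has virtually polycyclic fundamental group. He proved the same in dimension 4 under an additional hypothesis on the base of the torus fibration. To my knowledge, every previously known closed manifold with an integrable geodesic flow has virtually polycyclic fundamental group.

*Analytic integrals.* Paternain [P1] observed that, when $\pi_1(M)$ is finite, zero entropy implies rational ellipticity and hence (1). In October 2026, Chen–Jiang [CJ] and Liu–Liu–Zhang [LLZ] proved that analytic integrability implies zero entropy. This gives the analytic case of (1) for finite $\pi_1(M)$.

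For infinite $\pi_1(M)$, the difficulty is that $\tilde M$ may have infinite-dimensional homology. Paternain and Petean [PP] conjectured that zero entropy forces $\tilde M$ to have the rational homotopy type of a finite *elliptic* complex, meaning one with $\dim\pi_*\otimes\mathbb Q<\infty$. They proved this in dimensions 4 and 5, and when $M$ is a nilpotent space.

### New results

**Theorem A.** *For every $n\ge6$ and every $N$ there is a closed, aspherical, locally homogeneous, real-analytic Riemannian $n$-manifold $M$ such that:*

1. *its geodesic flow is smoothly integrable and $n$-semisimple;*
2. *$b_k(M)\ge N$ for every $0<k<n$;*
3. *$M$ retracts onto a totally geodesic closed hyperbolic surface of genus at least $N$.*

Thus the conjecture fails in every degree $0<k<n$, and no bound depending only on $n$ can replace it. The groups $\pi_1(M)$ contain nonabelian free groups, and every finitely generated group is a quotient of one of them. In particular, Butler's polycyclicity theorem does not extend to dimensions $n\ge6$.

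**Theorem B.** *If the geodesic flow of $M$ is analytically integrable, then (1) holds, and $\tilde M$ has the rational homotopy type of a finite elliptic complex. If equality holds in (1) for some $0<k<n$, then a finite cover of $M$ has the rational cohomology ring of $T^n$.*

Theorem B follows from the next result, which does not involve integrability.

**Theorem C.** *Suppose that $h_{\rm top}(g)=0$ and that $\pi_1(M)$ is virtually nilpotent of Hirsch length $r$. Then:*

1. *$H_*(\tilde M;\mathbb F)$ is finite-dimensional for every field $\mathbb F$;*
2. *$\tilde M$ has the rational homotopy type of a finite elliptic complex, whose top nonzero rational homology is in degree $n-r$;*
3. *(1) holds, and is strict for all $0<k<n$ unless $r=n$.*

Zero entropy forces $\pi_1(M)$ to have subexponential growth (Dinaburg), and groups of polynomial growth are virtually nilpotent (Gromov). So Theorem C proves the Paternain–Petean conjecture except when $\pi_1(M)$ has intermediate growth.

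The last theorem identifies the feature of smooth integrals that permits positive entropy. Call a function or form *flat* at a point if its Taylor series there vanishes.

**Theorem D.** *Let $F_1=H,\dots,F_n$ be commuting $C^\infty$ functions near $S^*M$, and put $\Phi=dF_1\wedge\dots\wedge dF_n$. Let $\mu$ be an ergodic invariant probability measure of positive entropy for the time-one geodesic flow on $S^*M$. Then $\Phi$ is flat at every point of $\operatorname{supp}\mu$.*

*In particular, $h_{\rm top}(g)=0$ if the flow is analytically integrable. It is also zero if the $F_i$ are polynomial in the momenta, with $C^\infty$ coefficients, and $\Phi\not\equiv0$.*

The analytic case is the entropy theorem of [CJ] and [LLZ], and our proof shares its strategy with [LLZ]. What is new is that no analyticity is needed. The polynomial case gives a version of Kolokol'tsov's obstruction in all dimensions: if $\pi_1(M)$ has exponential growth, no smooth metric on $M$ is integrable by polynomial integrals.

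I do not settle the smooth conjecture in dimensions $n\le5$ or for simply connected manifolds. Nor do I answer the four-dimensional Questions A and B of [Bu2].

## 2. Proof of Theorem A

We construct a torus bundle over a hyperbolic surface. On the universal cover, the momentum $p$ along the fibre is conserved and produces a potential on the hyperbolic plane. For generic $p$ this potential is confining and rotationally symmetric, so the motion is integrable. Moreover, the surface group acts properly on the set of generic $p$, so there are enough invariant functions of $p$.

We treat $n=6$ first.

### 2.1. The manifolds

Let $V=M_2(\mathbb R)$. Write $u\mapsto u'$ for Galois conjugation in $\mathbb Z[\sqrt3]$, and set
$$\mathcal O=\left\{\begin{pmatrix}u&v\\-v'&u'\end{pmatrix}:u,v\in\mathbb Z[\sqrt3]\right\}.$$
This is a subring of $V$ and a lattice in $V$. For $u=a+b\sqrt3$ and $v=c+d\sqrt3$, the determinant is $a^2+c^2-3(b^2+d^2)$. By descent modulo 3, this form has no nontrivial integer zero.

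Hence $\mathcal O$ is an order in a quaternion division algebra over $\mathbb Q$ that splits over $\mathbb R$. For such an order, $\mathcal O\cap SL_2(\mathbb R)$ is a discrete cocompact subgroup of $SL_2(\mathbb R)$ [Ka, Ch. 5]. By Selberg's lemma and residual finiteness, it has torsion-free subgroups $\Gamma$ of arbitrarily large finite index.

We use the model
$$X=\{x\in V:x=x^T>0,\ \det x=1\},\qquad g_X=\tfrac12\operatorname{tr}\big((x^{-1}dx)^2\big)$$
of the hyperbolic plane. The group $SL_2(\mathbb R)$ acts isometrically by $x\mapsto\gamma x\gamma^T$, and $\operatorname{tr}x=2\cosh\operatorname{dist}(I,x)$. The quotient $S=\Gamma\backslash X$ is a closed orientable surface whose genus tends to infinity with the index of $\Gamma$.

Give $X\times V$, with coordinates $(x,q)$, the metric
$$g=g_X+\operatorname{tr}(dq^T\,x^{-1}\,dq).$$
The group $V\rtimes SL_2(\mathbb R)$ acts transitively and isometrically by
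$$(\lambda,\gamma)(x,q)=(\gamma x\gamma^T,\gamma q+\lambda).$$
Since $\Gamma\mathcal O=\mathcal O$, we can form
$$M=(\mathcal O\rtimes\Gamma)\backslash(X\times V).$$
This is a closed, aspherical, locally homogeneous analytic manifold. It fibres over $S$ with fibre $V/\mathcal O\cong T^4$. These manifolds are classical in arithmetic geometry, as Kuga fibre varieties over Shimura curves.

The section $q=0$ is a component of the fixed set of the isometry $q\mapsto-q$. It is therefore a totally geodesic copy of $S$, and the bundle projection retracts $M$ onto it.

### 2.2. Three polynomial integrals

Let $\xi\in T_x^*X$, and let $p\in V$ be the momentum conjugate to $q$ under the pairing $\operatorname{tr}(p^Tdq)$. The element $(\lambda,\gamma)$ sends $p$ to $\gamma^{-T}p$. Every $\Gamma$-invariant function of $(x,\xi,p)$ descends to $T^*M$. Such functions do not depend on $q$, so their Poisson bracket is the bracket on $T^*X$, with $p$ as a parameter.

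Put
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad Z=Z(p)=Jpp^T\in\mathfrak{sl}_2(\mathbb R),$$
and consider
$$H=\tfrac12|\xi|^2+\tfrac12\operatorname{tr}(pp^Tx),\qquad \delta=\det p,\qquad L=\xi(Zx+xZ^T).$$
The first is the geodesic Hamiltonian. The identity $\gamma J\gamma^T=J$ gives $Z(\gamma^{-T}p)=\gamma Z(p)\gamma^{-1}$. It follows that all three functions are $SL_2(\mathbb R)$-invariant.

For fixed $p$, the function $L$ generates the cotangent lift of the isometric flow $\dot x=Zx+xZ^T$. This lift preserves $|\xi|^2$. It also preserves the potential, since with $a=pp^T$ we have
$$\operatorname{tr}\big(a(Zx+xZ^T)\big)=\operatorname{tr}\big(a(J+J^T)ax\big)=0.$$
Therefore $\{H,L\}=0$. Both $H$ and $L$ commute with all functions of $p$.

**Lemma 1.** *Fix $p$ with $\delta\ne0$. Each nonempty fibre of $(H,L):T^*X\to\mathbb R^2$ either is a single 2-torus of regular points or consists entirely of critical points. The critical set has measure zero.*

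*Proof.* By invariance we may assume $pp^T=|\delta|I$. Then $Z=|\delta|J$, and $\exp(sJ)$ rotates $X$ about $I$ through the angle $2s$. Take suitably oriented polar coordinates $(\rho,\theta)$ about $I$, with momenta $(p_\rho,\ell)$. Then
$$H=\tfrac12p_\rho^2+U_\ell(\rho),\qquad U_\ell(\rho)=\frac{\ell^2}{2\sinh^2\rho}+|\delta|\cosh\rho,\qquad L=2|\delta|\ell.$$

If $\ell\ne0$, then $U_\ell$ is strictly convex on $(0,\infty)$ and tends to infinity at both ends. At its minimum value the fibre is a circle of critical points. At every larger value of $H$ the fibre is a regular torus.

If $\ell=0$ and $H=|\delta|$, the fibre is the equilibrium point.

If $\ell=0$ and $H>|\delta|$, the fibre is the union of the rotations of one periodic radial orbit, so it is compact and connected. We check that the Hamiltonian fields of $H$ and $\ell$ are independent on it. For $\rho\ne0$, the second is $\partial_\theta$, while the first is nonzero and has no $\partial_\theta$ component. Over the centre, the second is nonzero and vertical, while the first is not vertical. The fibre is thus regular, and it is a torus by Liouville's theorem.

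The critical set is a proper analytic subset of $T^*X$, so it has measure zero. ∎

Let $\Sigma\subset T^*M$ be the union of $\{\delta=0\}$ and the set where the differentials of $H$ and $L$ in the variables $(x,\xi)$ are dependent. It is a closed analytic set of measure zero. It is also conic, that is, invariant under positive scaling of $(\xi,p)$, because $H,L,\delta$ are homogeneous.

### 2.3. Three smooth integrals

Let $G=\{\nu\in V:\det\nu=\pm1\}$. The quotient $Q=\Gamma\backslash G$ is a closed analytic 3-manifold with two components. The homomorphism
$$\nu:GL_2(\mathbb R)\to G,\qquad \nu(p)=|\delta|^{1/2}p^{-T},$$
satisfies $\nu(\gamma^{-T}p)=\gamma\nu(p)$ and $\nu(sp)=\nu(p)$ for $s>0$. The map $p\mapsto(|\delta|,\nu(p))$ is a diffeomorphism onto $(0,\infty)\times G$.

Choose an analytic map $(u_1,u_2,u_3):Q\to\mathbb R^3$ of rank three outside a closed null set. To obtain one, embed $Q$ analytically in a Euclidean space and compose with a linear projection that has rank three at one point of each component.

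Using the flat factor introduced in [Bu1, BT1], define
$$I_j(p)=e^{-1/\delta^2}\,u_j(\Gamma\nu(p))\quad(\delta\ne0),\qquad I_j(p)=0\quad(\delta=0).$$
These functions are $\Gamma$-invariant.

They are also smooth. Left-invariant vector fields on $G$ descend to the compact manifold $Q$, and $\nu$ is a homomorphism. So every iterated derivative of $u_j(\Gamma\nu(p))$ along left-invariant fields $p\mapsto pA$ is bounded. A constant field $E=p(p^{-1}E)$ is a combination of left-invariant fields, with coefficients that are polynomials divided by $\delta$. Hence, on bounded subsets of $V$, each partial derivative of $u_j(\Gamma\nu(p))$ is bounded by a constant times a power of $|\delta|^{-1}$. Each partial derivative of $I_j$ therefore tends to zero faster than every power of $|\delta|$, and the extension by zero is $C^\infty$.

The six functions $H,L,\delta,I_1,I_2,I_3$ descend to $T^*M$ and commute. The last four depend only on $p$, and for $\delta\ne0$,
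$$d\delta\wedge dI_1\wedge dI_2\wedge dI_3=e^{-3/\delta^2}\,d\delta\wedge\nu^*(du_1\wedge du_2\wedge du_3).$$
This form is nonzero outside a closed conic null set. Outside $\Sigma$, the functions $H$ and $L$ are independent in the variables $(x,\xi)$. So all six functions are independent outside a closed conic null set. Such a set meets $S^*M$ in a closed null set. The geodesic flow is therefore smoothly integrable.

### 2.4. Semisimplicity

Since $\Gamma$ is discrete, its action $p\mapsto\gamma^{-T}p$ on $GL_2(\mathbb R)$ is free and proper. Write $[p]$ for the orbit of $p$. The map
$$([p],L):S^*M\setminus\Sigma\longrightarrow(\Gamma\backslash GL_2(\mathbb R))\times\mathbb R$$
is a submersion to a 5-manifold. By Lemma 1, each nonempty fibre is a torus $T^2\times(V/\mathcal O)$. A submersion with compact connected fibres is a fibre bundle over its image.

Near each fibre, $H$, $L$ and the four entries of a local lift of $[p]$ are independent commuting integrals. The Liouville–Arnold theorem then gives angle-action charts.

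Finally, $\Sigma\cap S^*M$ is a nowhere dense compact analytic subset of $S^*M$. By Łojasiewicz's theorem [Ł], it is a subcomplex of a triangulation of $S^*M$. Thus the flow is 6-semisimple.

### 2.5. Higher dimensions and Betti numbers

For $n>6$, take the product with a flat torus $T^{n-6}$. Its momenta $\eta$ supply $n-6$ further integrals and add $\frac12|\eta|^2$ to $H$. The preceding arguments apply with $\eta$ as an additional parameter.

For every $n\ge6$ we now have a $T^{n-2}$-bundle $M\to S$. Its Serre spectral sequence has
$$E_2^{i,j}=H^i(S;\mathcal H^j),$$
where $\mathcal H^j$ is a rational local system of rank $\binom{n-2}{j}$. Only $i=0,1,2$ occur, so the column $i=1$ survives to $E_\infty$. The Euler characteristic of $H^*(S;\mathcal H^j)$ is $\chi(S)\binom{n-2}{j}$. Consequently
$$b_k(M)\ge\dim H^1(S;\mathcal H^{k-1})\ge|\chi(S)|\binom{n-2}{k-1}\qquad(0<k<n).$$
Taking $\Gamma$ of large index completes the proof of Theorem A. ∎

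## 3. Proof of Theorems C and B

Assume the hypotheses of Theorem C. Passing to a finite cover preserves the entropy and the universal cover, and cannot decrease rational Betti numbers. We may therefore assume that $\pi=\pi_1(M)$ is torsion-free nilpotent. We use three standard facts about such groups.

- There is a central series with $r$ infinite cyclic quotients. In particular, $\pi=\langle t_1\rangle\cdots\langle t_r\rangle$ for suitable $t_i$.
- The group ring $\mathbb F[\pi]$ is Noetherian (P. Hall).
- $\pi$ is the fundamental group of a closed manifold with universal cover $\mathbb R^r$ (Malcev).

### 3.1. Growth in the loop space algebra

Fix $x\in M$ and a field $\mathbb F$. Let $A=H_*(\Omega M;\mathbb F)$ be the Pontryagin algebra of the whole based loop space, including its noncontractible components. Its degree zero part is $\mathbb F[\pi]$.

**Lemma 2.** *For every finite subset of $A$, the products of at most $N$ of its elements span a space of dimension at most $e^{o(N)}$.*

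*Proof.* Let $\Omega^T(x,y)$ be the space of piecewise smooth paths $c:[0,1]\to M$ from $x$ to $y$ with $\int|\dot c|^2\le T^2$. Let $A^T$ be the image of $H_*(\Omega^T(x,x);\mathbb F)$ in $A$. Then $A=\bigcup_TA^T$.

Concatenate two paths of energies at most $T_1^2$ and $T_2^2$, dividing the time interval in the ratio $T_1:T_2$. The result has energy at most $(T_1+T_2)^2$. Hence
$$A^{T_1}A^{T_2}\subset A^{T_1+T_2}.$$
It therefore suffices to show that $\dim A^T\le e^{o(T)}$.

Let $D=\operatorname{diam}M$, and let $n_T(x,y)$ be the number of geodesics from $x$ to $y$ of length at most $T$. Concatenation with a shortest geodesic from $x$ to $y$ is a homotopy equivalence of path spaces. It maps $\Omega^T(x,x)$ into $\Omega^{T+D}(x,y)$.

For almost every $y$, the points $x$ and $y$ are not conjugate. Then $\Omega^{T+D}(x,y)$ has the homotopy type of a complex with $n_{T+D}(x,y)$ cells [Mi1, §16]. Thus $\dim A^T\le n_{T+D}(x,y)$ for almost every $y$.

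Now integrate over $y$ and use the following consequence of Yomdin's theorem, valid for every $C^\infty$ metric and every $x$ ([P2, Ch. 3]; see also [PP, §2]):
$$\limsup_{T\to\infty}\frac1T\log\int_Mn_T(x,y)\,dy\le h_{\rm top}(g).$$
The right side is zero, which proves the lemma. ∎

### 3.2. The universal cover has finite-dimensional homology

The argument is a loop space analogue of Milnor's argument [Mi2] on groups of subexponential growth. Homology in this subsection has coefficients in $\mathbb F$.

Suppose that $H_*(\tilde M)$ is infinite-dimensional. Since it vanishes above degree $n$, there is a least degree $k+1$ in which it is infinite-dimensional. We have $k\ge1$.

Let $B=H_*(\Omega\tilde M)\subset A$ be the homology of the component of contractible loops. It is a connected graded Hopf algebra. Let
$$\sigma:B_k\to H_{k+1}(\tilde M),\qquad \sigma(a)=\operatorname{ev}_*([S^1]\times a),$$
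be the homology suspension, and let $P\subset B_k$ be the space of primitive elements.

**Step 1: $W=\sigma(P)$ is infinite-dimensional.**

The Serre spectral sequence of the path fibration has $E^2_{i,j}=H_i(\tilde M)\otimes B_j$ and converges to the homology of a point. For $0<j<k$, the space $B_j$ is killed by differentials from the terms $E^s_{s,j-s+1}$ with $2\le s\le j+1\le k$. Induction on $j$ shows that $B_j$ is finite-dimensional for $j<k$.

It follows that the differentials
$$E^s_{k+1,0}\to E^s_{k+1-s,s-1}\qquad(2\le s\le k)$$
have finite-dimensional targets. So the space $E^{k+1}_{k+1,0}$ of transgressive classes has finite codimension in $H_{k+1}(\tilde M)$. This space is the image of $\sigma$.

Also, $P$ is the kernel of the reduced coproduct
$$B_k\to\bigoplus_{0<i<k}B_i\otimes B_{k-i},$$
so it has finite codimension in $B_k$. Thus $W$ has finite codimension in $H_{k+1}(\tilde M)$.

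**Step 2: there are $a\in P$ and $t\in\pi$ such that the elements $a_j=t^jat^{-j}$, $j\ge0$, are primitive and linearly independent.**

If the loop $\tau$ represents $t$, then conjugation by $t$ is induced by the map $c\mapsto\tau*c*\bar\tau$. It therefore preserves the coproduct and the space $P$.

The lift of $\tau*c*\bar\tau$ to $\tilde M$ is the deck translate of the lift of $c$, joined to the base point by the lift of $\tau$. Shrinking this joining path shows that
$$\sigma(tat^{-1})=t\cdot\sigma(a).$$
So $W$ is an $\mathbb F[\pi]$-submodule of $H_{k+1}(\tilde M)$. It is finitely generated, because the cellular chain modules of $\tilde M$ are finitely generated and $\mathbb F[\pi]$ is Noetherian.

Suppose that every $\langle t_i\rangle$-orbit in $W$ had finite-dimensional span. Start with a finite generating set of $W$ and apply $\langle t_r\rangle,\dots,\langle t_1\rangle$ in turn. The span stays finite-dimensional at each stage and equals $W$ at the end. This contradicts Step 1.

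Hence, for some $t=t_i$ and some $a\in P$, the vectors $t^j\sigma(a)$, $j\in\mathbb Z$, have infinite-dimensional span. They are then linearly independent, since every proper quotient of $\mathbb F[t,t^{-1}]$ is finite-dimensional. As $\sigma(a_j)=t^j\sigma(a)$, the $a_j$ are independent.

**Step 3: the products $a_{j_1}\cdots a_{j_m}$ with $j_1<\dots<j_m$ are linearly independent.**

Different values of $m$ give different degrees, so fix $m\geq1$. Apply the iterated coproduct $B\to B^{\otimes m}$ and project to $B_k^{\otimes m}$. Since the $a_j$ are primitive, the product maps to
$$\sum_{\alpha\in S_m}\pm\,a_{j_{\alpha(1)}}\otimes\dots\otimes a_{j_{\alpha(m)}}.$$
The tensors $a_{i_1}\otimes\dots\otimes a_{i_m}$ are linearly independent. Different index sets involve disjoint collections of these tensors. So the displayed sums are independent, in every characteristic.

**Step 4: the contradiction.**

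For $\varepsilon\in\{0,1\}^N$ we have
$$a^{\varepsilon_0}t\,a^{\varepsilon_1}t\cdots a^{\varepsilon_{N-1}}t=a_0^{\varepsilon_0}a_1^{\varepsilon_1}\cdots a_{N-1}^{\varepsilon_{N-1}}\,t^N.$$
Since $t$ is invertible, Step 3 shows that these $2^N$ elements of $A$ are independent. Each is a product of at most $2N$ elements of $\{a,t\}$. This contradicts Lemma 2 and proves part 1 of Theorem C.

### 3.3. Ellipticity and duality

From now on, coefficients are rational. The space $\tilde M$ is simply connected and has finite-dimensional homology. So there is a finite simply connected complex $K$ and a map $K\to\tilde M$ inducing an isomorphism on rational homology [FHT, §9]. By the Whitehead–Serre theorem, this map also induces an isomorphism on the rational homology of loop spaces.

The Technical Lemma of [PP] applies to any map $f$ from a finite simply connected complex to $M$. It states that $h_{\rm top}(g)>0$ if
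$$\limsup_{m\to\infty}\frac1m\log\sum_{j\le m}\operatorname{rank}H_j(\Omega f)>0.$$
Hence $\sum_{j\le m}b_j(\Omega K)$ grows subexponentially. For a finite simply connected complex that is not elliptic, this sum grows exponentially [FHT, §33]. Thus $K$ is elliptic.

Put $\beta_j=b_j(\tilde M)$ and $d=n-r$. For a $\mathbb Q[\pi]$-module $C$ there is the Cartan–Leray spectral sequence
$$H^i\big(\pi;\operatorname{Hom}(H_j(\tilde M),C)\big)\Longrightarrow H^{i+j}(M;C).\tag{2}$$

Take $C=\mathbb Q[\pi]$. Since $\beta_j$ is finite, the coefficient module is $H_j(\tilde M)^*\otimes\mathbb Q[\pi]$ with the diagonal action. This module is free of rank $\beta_j$. Moreover, $H^i(\pi;\mathbb Q[\pi])=H_c^i(\mathbb R^r)$ is $\mathbb Q$ for $i=r$ and zero otherwise. So (2) has a single nonzero column. Poincaré duality on $\tilde M$ now gives
$$\beta_j=\dim H^{r+j}(M;\mathbb Q[\pi])=\dim H_c^{r+j}(\tilde M)=\beta_{d-j}.\tag{3}$$
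In particular $d\ge0$, $\beta_d=1$, and $\beta_j=0$ for $j>d$. This proves part 2.

### 3.4. The Betti numbers

We first show that
$$\beta_m<\binom dm\qquad(0<m<d).\tag{4}$$
Bounds of this kind for elliptic spaces are known [P1, Pav]. We include a short derivation.

Let the minimal Sullivan model of $K$ have even generators of degrees $2a_1\ge\dots\ge2a_e\ge2$ and odd generators of degrees $2c_1-1\ge\dots\ge2c_s-1\ge3$. By results of Halperin and Friedlander–Halperin ([FH]; [FHT, §32]),
$$e\le s,\qquad c_i\ge2a_i\ \ (i\le e),\qquad d=\sum_{i\le e}2(c_i-a_i)+\sum_{i>e}(2c_i-1).$$
Each summand is at least 2, so $s\le d/2$.

The Hilbert series of the model is
$$\prod_{i\le e}\frac{1+z^{2c_i-1}}{1-z^{2a_i}}\ \prod_{i>e}(1+z^{2c_i-1}).$$
Each of these $s$ factors has all coefficients in $\{0,1\}$. The product is therefore bounded coefficientwise by $(1-z)^{-s}$. For $1\le m\le d/2$ we obtain
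$$\beta_m\le\binom{s+m-1}{m}\le\binom{d-1}{m}<\binom dm.$$
The symmetry (3) gives the remaining cases of (4).

Next, every finite-dimensional $\mathbb Q[\pi]$-module $U$ satisfies
$$\dim H^i(\pi;U)\le\binom ri\dim U.$$
This follows by induction on $r$. For an extension $1\to\pi'\to\pi\to\mathbb Z\to1$, the Wang sequence bounds the left side by $\dim H^i(\pi';U)+\dim H^{i-1}(\pi';U)$.

Now (2), with $C=\mathbb Q$, yields
$$b_k(M)\le\sum_m\binom r{k-m}\beta_m\le\sum_m\binom r{k-m}\binom dm=\binom nk.$$

Suppose $r<n$. Then $d\ge2$, because $\beta_d=1$ and $\beta_1=0$. For $0<k<n$, the integer $m=\max(1,k-r)$ satisfies $0<m<d$ and $0\le k-m\le r$. By (4), the corresponding term makes the second inequality strict. This completes the proof of Theorem C. ∎

### 3.5. Proof of Theorem B

By Taimanov's theorem [T], $\pi_1(M)$ is virtually abelian. The entropy vanishes by [CJ, LLZ], or by Theorem D, which is proved independently below. Theorem C gives (1) and rational ellipticity.

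If equality holds in (1) for some $0<k<n$, then $r=n$ and $\tilde M$ is rationally acyclic. Pass to a finite cover with fundamental group $\mathbb Z^n$. By (2), its classifying map to $T^n$ induces an isomorphism of rational cohomology rings. ∎

## 4. Proof of Theorem D

As in [LLZ], we compare Ziglin's initial forms with Lyapunov exponents. That paper places the measure on a minimal invariant analytic submanifold. In the smooth setting we use limits of secant directions inside unstable manifolds instead.

Let $\varphi$ be the time-one map and $\omega$ the symplectic form. Let $\mathcal A=\mathbb R[F_1,\dots,F_n]$. Its elements commute and are $\varphi$-invariant near $S^*M$.

For $f\in\mathcal A$ and $y\in S^*M$, let $\operatorname{ord}_yf$ be the order of vanishing of $f$ at $y$. If it is finite, let $\operatorname{in}_yf$ be the lowest nonzero term of the Taylor series. This is a homogeneous polynomial on the symplectic vector space $E_y=T_y(T^*M)$. Taking lowest terms in $\{f,f'\}=0$ shows that these initial forms Poisson commute on $E_y$.

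**Lemma 3** (Ziglin's lemma [Z], for smooth germs). *If $\Phi$ is not flat at $y$, there are $f_1,\dots,f_n\in\mathcal A$, vanishing to finite positive order at $y$, whose initial forms have generically independent differentials.*

*Proof.* Consider the tuples in $\mathcal A$ that vanish at $y$ and for which $df_1\wedge\dots\wedge df_n$ is not flat at $y$. The tuple $F_i-F_i(y)$ is one. For any such tuple, the orders $m_i=\operatorname{ord}_yf_i$ are finite. Choose a tuple minimizing the nonnegative integer
$$\Delta=\operatorname{ord}_y(df_1\wedge\dots\wedge df_n)-\sum_i(m_i-1).$$
If $\Delta=0$, the initial forms have generically independent differentials.

Otherwise they are algebraically dependent, by the Jacobian criterion. Give the variable $z_i$ weight $m_i$. Choose a nonzero weighted homogeneous polynomial $R$ of least weight $w$ with $R(\operatorname{in}_yf_1,\dots,\operatorname{in}_yf_n)=0$. Then $\operatorname{ord}_yR(f)>w$.

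Some derivative $R_i=\partial R/\partial z_i$ is nonzero. By minimality of $w$, we have $\operatorname{ord}_yR_i(f)=w-m_i$. Replace $f_i$ by $R(f)$. The wedge product is multiplied by $R_i(f)$, so its order increases by exactly $w-m_i$. The order of the $i$th function increases by more than $w-m_i$. Thus $\Delta$ decreases, a contradiction. ∎

The set where $\Phi$ is flat is closed and invariant. Suppose that it does not contain $\operatorname{supp}\mu$. By ergodicity it then has measure zero. We derive a contradiction in four steps.

**Step 1: orders of vanishing are constant.** For integers $l,m\ge0$, consider the space of polynomials $R$ of degree at most $l$ with $\operatorname{ord}_yR(F)\ge m$. As a function of $y$, this subspace is Borel and invariant, so it is constant almost everywhere.

There are only countably many pairs $(l,m)$. Hence there is an invariant set $Y$ of full measure on which $\operatorname{ord}_yf$ is independent of $y$, simultaneously for all $f\in\mathcal A$. We may also assume that at each $y\in Y$ the form $\Phi$ is not flat and the Oseledets splitting $E_y=\bigoplus_\lambda E_y^\lambda$ exists.

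**Step 2: a linear symmetry.** Let $\Lambda:E_y\to E_y$ act on $E_y^\lambda$ as multiplication by $\lambda$. Suppose that $f\in\mathcal A$ has finite order $m\ge1$ on $Y$. The symmetric $m$-linear forms $D^mf_y$ are intrinsically defined on $Y$. They are uniformly bounded because $S^*M$ is compact.

For $v_i\in E_y^{\lambda_i}$ and $j\in\mathbb Z$, invariance gives
$$|D^mf_y(v_1,\dots,v_m)|=|D^mf_{\varphi^jy}(D\varphi^jv_1,\dots,D\varphi^jv_m)|\le e^{j\sum\lambda_i+o(|j|)}.$$
Letting $j\to+\infty$ or $j\to-\infty$ shows that the left side vanishes unless $\sum\lambda_i=0$. Hence $\operatorname{in}_yf$ is invariant under the flow $e^{s\Lambda}$. The same argument applied to $\omega$ gives
$$\omega(\Lambda v,w)+\omega(v,\Lambda w)=0.\tag{5}$$

**Step 3: a translation symmetry.** We use the following consequence of the Ledrappier–Young entropy formula [LY]. For an ergodic measure of positive entropy of a $C^2$ diffeomorphism of a compact manifold, the conditional measures on unstable manifolds have positive pointwise dimension. In particular, they have no atoms.

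These conditional measures give full mass to $Y$ almost surely. We may therefore choose $y\in Y$ and points $y_j\in Y\setminus\{y\}$ converging to $y$ inside its local unstable manifold. In a chart, a subsequence of $(y_j-y)/|y_j-y|$ converges to a nonzero vector
$$v\in\bigoplus_{\lambda>0}E_y^\lambda.$$
Thus $\Lambda v\ne0$.

If $f$ has order $m\ge1$ on $Y$, its partial derivatives of order $m-1$ vanish at $y$ and at every $y_j$. Taking difference quotients gives $D^mf_y(v,\cdot,\dots,\cdot)=0$. So $\operatorname{in}_yf$ is invariant under translation in the direction $v$.

**Step 4: the contradiction.** Take $f_1,\dots,f_n$ from Lemma 3 and put $P_i=\operatorname{in}_yf_i$. The $P_i$ commute and are generically independent. So for $w$ in a dense open subset of $E_y$, the space $\bigcap_i\ker dP_i(w)$ is Lagrangian.

By Steps 2 and 3, this space contains both $\Lambda w$ and $v$. Therefore $\omega(v,\Lambda w)=0$ on a dense set, and hence for all $w$. By (5), $\Lambda v=0$. This contradicts Step 3 and proves the first assertion of Theorem D.

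**The two special cases.** By the variational principle, it remains to show that $\Phi$ is nowhere flat on $S^*M$.

In the analytic case this follows from the identity theorem, since $S^*M$ is connected.

Suppose instead that the $F_i$ are polynomial in the momenta and that $\Phi$ is flat at $(x_0,p_0)$. Let $C(x,p)$ be any coefficient of $\Phi$ in cotangent coordinates. Each polynomial $\partial_x^\alpha C(x_0,\cdot)$ is flat at $p_0$, so it is zero. Hence $\Phi$ is flat on the whole fibre $T_{x_0}^*M$.

The set where $\Phi$ is flat is invariant under the geodesic flow. By the Hopf–Rinow theorem it therefore meets every cotangent fibre, and by the preceding argument it contains every fibre. This gives $\Phi\equiv0$, contrary to the hypothesis. ∎
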